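\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sch}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

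\title[KdV-Type Equations and the Kaup--Newell Hierarchy]
{Large Data Well-Posedness for KdV-Type Equations and the Kaup--Newell Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that KdV-type equations whose cubic nonlinearity contains two
derivatives, with arbitrary complex coefficients, are locally well-posed in
$H^s(\R)$, $s\ge 3/4$, for data of any size. This removes the smallness
hypothesis from a theorem of Chen, Chen and Wang. For the third-order
Kaup--Newell flow we extend global well-posedness from $s\ge3/4$ to all
$s\ge0$, which includes the scaling-critical space $L^2(\R)$. The same result,
with uniform-in-time $H^s$ bounds, holds for every flow of the Kaup--Newell
hierarchy. Its proof applies the Phragm\'en--Lindel\"of principle to the
propagator of the time part of the Lax pair.
\end{abstract}

\maketitle

\section{Introduction}

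This paper has two parts. The first concerns the Cauchy problem
\begin{equation}\label{eq0}
\begin{cases}
u_t-u_{xxx}=\cN_3(u,\bar u)+\cN_5(u,\bar u)=:\cN(u),\qquad (x,t)\in\R\times\R,\\
u(x,0)=u_0(x).
\end{cases}
\end{equation}
Here $\cN_3$ is any complex linear combination of cubic monomials in $u,\bar u$
that carry two $x$-derivatives in total, and $\cN_5$ is any such combination of
quintic monomials that carry one. The equation and the $L^2$ norm are both
invariant under $u\mapsto \ell^{1/2}u(\ell x,\ell^3t)$.

For sufficiently regular data, local well-posedness of such equations goes back
to Kenig, Ponce and Vega, and the regularity was lowered by Harrop-Griffiths;
see \cite{HG} and the references there. Recently M.~Chen, T.~Chen and Z.~Wang
\cite[Theorem 1.1]{CCW} reached $H^s$, $s\ge3/4$, under the assumption that
$\|u_0\|_{L^2}$ is small. The assumption comes from terms such as
$|u|^2u_{xx}$. Local smoothing recovers both derivatives, but at the price of a
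factor $\|u\|_{L^2_xL^\infty_t}^2\ge\|u_0\|_{L^2}^2$, which neither rescaling
nor a short time interval makes small. Our first result removes the assumption.
The space $S^s(I)\subset C(I;H^s)$ is defined in Section~\ref{sec2}.

\begin{thm}\label{thm-lwp}
Let $s\ge3/4$ and $R\ge1$. There is $c=c(s,R,\cN)>0$ such that, for every
$u_0\in H^s(\R)$ with $\|u_0\|_{L^2}\le R$, problem \eqref{eq0} has a solution
\[
u\in S^s([-T,T]),\qquad T=c\,(1+\|u_0\|_{\dot H^{3/4}})^{-4}.
\]
It is unique in $S^{3/4}([-T,T])$. On every ball of $H^s(\R)$, with a common
$T$, the data-to-solution map is Lipschitz into $C([-T,T];H^s(\R))$.
\end{thm}

\begin{rem}
As reported in \cite{CCW}, work of M.~Chen, T.~Chen and Xiao shows that the
class \eqref{eq0} contains equations whose solution map is not $C^3$ for
$s<3/4$. An iteration argument therefore cannot lower the exponent for the
whole class.
\end{rem}

Following Bejenaru and Tataru \cite{BT} and Harrop-Griffiths \cite{HG}, we
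rescale and freeze the large low-frequency part of the datum. This leaves a
linear term $b(x)v_{xx}$ with $b$ large in $L^1$. Since Airy waves travel in
one direction, the corresponding Duhamel operator is almost a Volterra operator
in $x$. Its Neumann series then converges however large $\|b\|_{L^1}$ is, and no
structure of the coefficients is needed. Our multilinear estimates combine local
smoothing with modulation bounds, as in \cite{IK,CCW}.

In the second part we go below $3/4$ for the integrable example studied in
\cite{CCW}, the third-order Kaup--Newell flow
\begin{equation}\label{KN3}
u_t=u_{xxx}+3i(|u|^2u_x)_x-\tfrac32(|u|^4u)_x ,
\end{equation}
and for the rest of its hierarchy. The spectral problem of Kaup and Newell
\cite{KN} is
\begin{equation}\label{spec}
\psi_x=U\psi,\qquad
U=-i\lambda^2\sigma_3+\lambda\begin{pmatrix}0&u\\-\bar u&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.
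\end{equation}
The system
\begin{equation}\label{abc}
\beta_x=-2i\lambda^2\beta-2\lambda u\alpha,\qquad
\gamma_x=2i\lambda^2\gamma-2\lambda\bar u\alpha,\qquad
\alpha^2+\beta\gamma=1
\end{equation}
has a unique formal solution $\alpha=\sum_{j\ge0}\alpha_j\lambda^{-2j}$,
$(\beta,\gamma)=\sum_{j\ge0}(\beta_j,\gamma_j)\lambda^{-2j-1}$ with
$\alpha_0=1$. Explicitly, $\beta_0=iu$, $\gamma_j=\bar\beta_j$, and for $j\ge1$
\[
2\alpha_j=-\sum_{l=1}^{j-1}\alpha_l\alpha_{j-l}
-\sum_{l=0}^{j-1}\beta_l\bar\beta_{j-1-l}\in\R,\qquad
\beta_j=\tfrac i2\pa_x\beta_{j-1}+iu\alpha_j .
\]
The Kaup--Newell flow of order $n\ge2$ is
\begin{equation}\label{KNn}
u_t=\nu\,\pa_x\beta_{n-1},\qquad \nu=i(-2)^{n-1}.
\end{equation}
For $n=2$ this is the derivative NLS equation $iu_t+u_{xx}+i(|u|^2u)_x=0$, and
for $n=3$ it is \eqref{KN3}. The space $L^2$ is scaling-critical for every $n$.

Differentiating the last equation in \eqref{abc} gives
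$\alpha_x=\lambda(u\gamma+\bar u\beta)$. From this and the recursion,
\eqref{KNn} is equivalent to $U_t-V_x+[U,V]=0$ with
\begin{equation}\label{V}
V=\nu\sum_{j=0}^{n-1}\lambda^{2(n-j)-1}
\begin{pmatrix}\lambda\alpha_j&\beta_j\\ \bar\beta_j&-\lambda\alpha_j\end{pmatrix}.
\end{equation}
A \emph{smooth solution} of \eqref{KNn} is a solution in $C(I;H^\infty)$, where
$I\ni0$ is an interval and $H^\infty=\bigcap_rH^r$. Smooth solutions conserve
the $L^2$ norm, because $\pa_t|u|^2=-2i\nu\,\pa_x\alpha_n$.

For $n=2$, Bahouri and Perelman \cite{BP} proved global well-posedness in
$H^{1/2}$. Harrop-Griffiths, Killip, Ntekoume and Vi\c san \cite{HGKNV} extended
it to all $s\ge0$ by the method of commuting flows, building on
\cite{KNV,HGKV}. For even $n$, Adams \cite{Adams} proved local well-posedness
for $s\ge n/4$. For $n=3$, the paper \cite{CCW} gives global well-posedness for
$s\ge3/4$ and a priori bounds for $0\le s<1$. We know of no well-posedness
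result in $H^s$ with $s<n/4$ for any $n\ge3$. Our second result reaches the
critical space for all $n$.

\begin{thm}\label{thm-gwp}
Let $n\ge2$. Every $u_0\in H^\infty(\R)$ generates a global smooth solution of
\eqref{KNn}, and there is a unique continuous map
$\Phi:\R\times L^2(\R)\to L^2(\R)$ such that $u(t)=\Phi_tu(0)$ for every smooth
solution $u$. Moreover:
\begin{itemize}
\item[(i)] $\Phi_t\Phi_{t'}=\Phi_{t+t'}$ and $\|\Phi_tf\|_{L^2}=\|f\|_{L^2}$;
\item[(ii)] if $t_j\to t$ and $f_j\wto f$ weakly in $L^2$, then
$\Phi_{t_j}f_j\wto\Phi_tf$;
\item[(iii)] for every $s\ge0$, $\Phi$ maps $\R\times H^s$ continuously into
$H^s$, and
\[
\sup_{t\in\R}\|\Phi_tf\|_{H^s}\le C_s(\|f\|_{H^s}).
\]
\end{itemize}
\end{thm}

As in \cite{HGKNV}, well-posedness at low regularity means that the smooth flow
has a continuous extension. We do not claim that the individual nonlinear terms
make sense for $L^2$ solutions.

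\begin{cor}\label{cor}
Equation \eqref{KN3} is globally well-posed in $H^s(\R)$ for every $s\ge0$. For
$s\ge3/4$ its solutions agree with those of Theorem~\ref{thm-lwp}.
\end{cor}

The proof of Theorem~\ref{thm-gwp} uses no dispersive estimate. Let $\cT$ solve
$\cT_t=V\cT$ at a fixed point $x$. It is an entire function of $\lambda$.
Although $V$ contains $n-1$ derivatives of $u$, we show that the growth of $\cT$
is controlled by $\|u\|_{L^2}$ alone. Along a weakly convergent sequence of data
these functions thus form a normal family. The quotient of two limit points is
bounded on every ray off the coordinate axes, so it is constant. This gives weak
convergence of the solutions, and time reversibility upgrades it to strong
convergence.

Several ingredients have a history. The action of the time propagator on Weyl
solutions is classical; see \cite{Sa,LY}, and \cite{KKZ} for a recent use of
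entire transfer matrices for the KdV hierarchy. The Phragm\'en--Lindel\"of step
is modelled on Bennewitz's proof \cite{Be} of the Borg--Marchenko theorem.
Extending a subharmonic bound across a line is an argument of
Levinson--Sj\"oberg type \cite{Do}. Selecting a good frequency scale by
pigeonholing appears in \cite{HGKV}. We construct smooth solutions from
regularized flows of the kind introduced in \cite{KV,KNV}. The Sobolev bounds
follow the scheme of \cite{KVZ,KNV,BLP,CCW} and use two results of
\cite{HGKV,BLP}, stated in Lemma~\ref{quoted}.

Section~\ref{sec2} contains the function spaces and linear estimates, and
Section~\ref{sec3} proves Theorem~\ref{thm-lwp}. Section~\ref{sec4} gives the a
priori bounds and global smooth solutions for the hierarchy.
Section~\ref{sec5} proves Theorem~\ref{thm-gwp} and Corollary~\ref{cor}.

\medskip
{\bf Notations.} Fix a smooth even $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$
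and supported in $[-2,2]$. Frequencies $N,M,N_i$ range over $\{1,2,4,\dots\}$.
The multiplier $P_{\le K}$ has symbol $\chi(\xi/K)$, and $P_{>K}=1-P_{\le K}$.
We set $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $u_N=P_Nu$.
A fattened projection $\tilde P_N$ satisfies $\tilde P_NP_N=P_N$; for $N\ge2$
its symbol is supported in $N/4\le|\xi|\le4N$. We write $W(t)=e^{t\pa_x^3}$ and
$\|\cdot\|_p=\|\cdot\|_{L^p(\R)}$. The multiplier $Q_{\le\Lambda}$ has symbol
$\chi((\tau+\xi^3)/\Lambda)$, and $Q_{>\Lambda}=1-Q_{\le\Lambda}$. A bounded set
in $H^s$ is \emph{equicontinuous} if $\|P_{>K}f\|_{H^s}\to0$ uniformly on it as
$K\to\infty$.

\section{Preliminaries}\label{sec2}

\subsection{Function spaces}
Set
\[
[u]=\sup_{h\ne0}|h|^{-1/2}\|u(t+h)-W(h)u(t)\|_{L^2_{x,t}} .
\]
The operator $Q_{\le\Lambda}$ averages $W(h)u(t-h)$ against a Schwartz function
of $h$ of width $\Lambda^{-1}$ and integral one. Hence
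\begin{equation}\label{mod}
\|Q_{>\Lambda}u\|_{L^2_{x,t}}\les\Lambda^{-1/2}[u].
\end{equation}
Directly from the definition we also have
\begin{equation}\label{cut}
[\chi(t)u]+[\one_{t>0}u]\les[u]+\|u\|_{L^\infty_tL^2_x}.
\end{equation}

\begin{defn}
Let
\begin{align*}
\|u\|_{S_N}&=\|u\|_{L^\infty_tL^2_x}+N\|u\|_{L^\infty_xL^2_t}
+N^{-\frac14}\|u\|_{L^4_xL^\infty_t}+N^{-\frac34}\|u\|_{L^2_xL^\infty_t}+[u],\\
\|F\|_{Y_N}&=\inf\big\{\|F_1\|_{L^1_tL^2_x}+N^{-1}\|F_2\|_{L^1_xL^2_t}
+N^{-1}\|F_3\|_{L^2_{x,t}}\big\},
\end{align*}
where the infimum is over $F=F_1+F_2+F_3$ with the Fourier transform of $F_3$
supported in $|\tau+\xi^3|\ge N^2$. The spaces $S^s\subset C(\R;H^s)$ and $Y^s$
are defined by
\[
\|u\|_{S^s}^2=\sum_NN^{2s}\|u_N\|_{S_N}^2,\qquad
\|F\|_{Y^s}^2=\sum_NN^{2s}\|P_NF\|_{Y_N}^2 .
\]
Finally, $S^s(I)$ consists of the restrictions to $t\in I$, with the quotient
norm.
\end{defn}

These norms are invariant under translations and complex conjugation. In
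particular $\|\pa_xu_N\|_{S_N}\les N\|u_N\|_{S_N}$, and conjugates may be
ignored in multilinear estimates.

\subsection{Basic estimates}
The local smoothing and maximal function estimates of Kenig, Ponce and Vega
\cite{KPV1,KPV2}, in the dyadic form also used in \cite{CCW}, state that
$w=\chi(t)W(t)\tilde P_Nf$ satisfies
\begin{equation}\label{KPV}
N\|w\|_{L^\infty_xL^2_t}+N^{-\frac14}\|w\|_{L^4_xL^\infty_t}
+N^{-\frac34}\|w\|_{L^2_xL^\infty_t}\les\|f\|_2 .
\end{equation}
For $N\ge2$ the first bound holds without the time cutoff.

\begin{lem}\label{disp}
The operators $\tilde P_NQ_{\le\Lambda}$ are uniformly bounded
\begin{itemize}
\item[(a)] on $L^p_tL^2_x$ and $L^p_xL^2_t$, $1\le p\le\infty$, if $N\ge2$;
\item[(b)] on $L^p_xL^\infty_t$, $1\le p\le\infty$, if $\Lambda\ge N^3$.
\end{itemize}
\end{lem}

\begin{proof}
The bound on $L^p_tL^2_x$ follows from the averaging formula. Let
$d=\min(N,\Lambda/N^2)$. For fixed $\tau$ the symbol is supported in a set of
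$\xi$ of measure $O(d)$, and its second $\xi$-derivative is $O(d^{-2})$. Its
inverse Fourier transform in $\xi$ is therefore $O(d(1+d|x|)^{-2})$, uniformly
in $\tau$. Plancherel's theorem in $t$ and Young's inequality in $x$ give (a).
In case (b) the symbol is a bump function adapted to $|\xi|\les N$,
$|\tau|\les\Lambda$, so the kernel is bounded in $L^1(\R^2)$.
\end{proof}

Write $\cD F=\chi(t)\int_0^tW(t-t')F(t')\,dt'$. The splitting of the retarded
kernel in the next proof is of the type used in \cite{IK,BIKT}.

\begin{prop}\label{lin}
For $s\ge0$,
\begin{equation}\label{lin1}
\|\chi(t)W(t)f\|_{S^s}\les\|f\|_{H^s},\qquad
\|P_N\cD F\|_{S_N}\les\|P_NF\|_{Y_N}.
\end{equation}
If $N\ge2$ and $F\in L^1_xL^2_t$ vanishes for $t<0$, then for every $x$
\begin{equation}\label{oneside}
\|P_N\cD F(x,\cdot)\|_{L^2_t}\les N^{-2}\int_\R
\big(\one_{y<x}+\langle x-y\rangle^{-2}\big)\|F(y,\cdot)\|_{L^2_t}\,dy .
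\end{equation}
\end{prop}

\begin{proof}
The first bound follows from \eqref{KPV} and \eqref{cut}. For the second it is
enough to estimate $\tilde P_N\cD F$ when $F$ is of one of the three types in
the definition of $Y_N$.

If $F\in L^1_tL^2_x$, then $\tilde P_N\cD F$ is an integrable superposition of
free waves, multiplied by $\chi(t)$ and cut off to half-lines in time. So
\eqref{KPV} and \eqref{cut} apply. By Bernstein's inequality this also covers
$F\in L^1_xL^2_t$ when $N=1$, since only the times $|t|\le2$ matter.

If $F$ is of the third type, let $w=(\pa_t-\pa_x^3)^{-1}\tilde P_NF$, so that
$\tilde P_N\cD F=\chi\,(w-W(t)w(0))$. By Cauchy--Schwarz in $\sigma=\tau+\xi^3$,
\[
w=\int e^{it\sigma}W(t)\tilde P_Nf_\sigma\,d\sigma,\qquad
\int\|f_\sigma\|_2\,d\sigma\les N^{-1}\|F\|_{L^2_{x,t}} .
\]
With \eqref{KPV} this controls the mixed norms. Also
$[w]^2\les\|w\|_{L^2_{x,t}}\|F\|_{L^2_{x,t}}\les N^{-2}\|F\|_{L^2_{x,t}}^2$.

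Now let $F\in L^1_xL^2_t$, $N\ge2$, and
$w=\int_{-\infty}^tW(t-t')\tilde P_NF\,dt'$. Again
$\tilde P_N\cD F=\chi\,(w-W(t)w(0))$. The dual of local smoothing gives
\[
\Big\|\int_JW(-t')\tilde P_NF\,dt'\Big\|_2\les N^{-1}\|\one_J(t)F\|_{L^1_xL^2_t}
\]
for every interval $J$. This bounds $\|w\|_{L^\infty_tL^2_x}$. Taking
$J=[t,t+h]$ and applying Minkowski's inequality to the $L^2_t$ norm, it also
bounds $[w]$.

Let $G_N(x,t)$ be the kernel of $W(t)\tilde P_N$. If $xt\le0$, the derivative of
the phase $x\xi-t\xi^3$ has size $|x|+N^2|t|$. Integration by parts gives
\[
\one_{t>0}G_N=\one_{x>0}G_N+H_N,\qquad |H_N(x,t)|\les N(1+N|x|+N^3|t|)^{-10}.
\]
Therefore
\[
w(x,t)=\int_{y<x}(W(t)g_y)(x)\,dy+(H_N*F)(x,t),\qquad
g_y=\int F(y,t')W(-t')\tilde P_N\delta_y\,dt' .
\]
By Plancherel's theorem, $\|g_y\|_2\les N^{-1}\|F(y,\cdot)\|_{L^2_t}$. We apply
\eqref{KPV} to the first term. For the second we use
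\[
\|H_N(x,\cdot)\|_{L^1_t}\les N^{-2}\langle x\rangle^{-2},\qquad
\|H_N\|_{L^p_xL^2_t}\les N^{-\frac12-\frac1p}\quad(p=2,4).
\]
This gives the remaining three norms. The same formula, with $P_N$ in place of
$\tilde P_N$, gives \eqref{oneside}, since $w(0)=0$ in that case.
\end{proof}

\section{Local well-posedness}\label{sec3}

In the multilinear estimates all functions are supported in $|t|\le2$.

\subsection{Trilinear estimates}
Let $N_1\ge N_2\ge N_3$ be the input frequencies, $N$ the output frequency, and
$\mu=\min(N,N_2)$. The interaction vanishes unless $\max(N,N_2)\sim N_1$. We may
thus assume $N\les N_1$ and $N_1/N\sim N_2/\mu$.

\begin{prop}\label{tri}
Let $u_i$ have frequency support in that of $P_{N_i}$, with
$\|u_i\|_{S_{N_i}}\le1$. Then
\[
N_1^2\|P_N(u_1u_2u_3)\|_{Y_N}\les\Gamma A,\qquad
A=(N_1/N)^{\frac34}(N_2N_3)^{\frac34},
\]
where
\begin{itemize}
\item[(a)] $\Gamma=1$ if $N_3>2^{-20}\mu$ and $N_2\le N$;
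\item[(b)] $\Gamma=(N/N_3)^{1/4}$ if $N_3>2^{-20}\mu$ and $N<N_2$;
\item[(c)] $\Gamma=N_2^{-1/4}$ if $N_3\le2^{-20}\mu$.
\end{itemize}
\end{prop}

\begin{proof}
Let $F=u_1u_2u_3$. Placing $u_1$ in $L^\infty_xL^2_t$, we get
\begin{equation}\label{two}
N_1^2N^{-1}\|F\|_{L^1_xL^2_t}\le\frac{N_1}{N}(N_2N_3)^{\frac34},\qquad
N_1^2\|F\|_{L^2_{x,t}}\le N_1(N_2N_3)^{\frac14}.
\end{equation}
Both quantities control $N_1^2\|P_NF\|_{Y_N}$, the second because of the time
support. In case (a), $N\sim N_1$ and the first bound suffices. In case (b),
$N_1\sim N_2$ and we take the geometric mean of the two.

In case (c), with $\xi=\xi_1+\xi_2+\xi_3$,
\[
|\xi^3-\xi_1^3-\xi_2^3-\xi_3^3|=3|\xi-\xi_3||\xi_1+\xi_3||\xi_2+\xi_3|
\ge\tfrac3{64}NN_1N_2 .
\]
Let $\Lambda=2^{-8}NN_1N_2$. Then $\Lambda\sim N_1^2\mu$ and
$\Lambda\ge\max(N^2,N_3^3)$. Write $u_i^l=Q_{\le\Lambda}u_i$ and
$u_i^h=Q_{>\Lambda}u_i$. The expression above exceeds $8\Lambda$, so
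$Q_{\le\Lambda}P_N(u_1^lu_2^lu_3^l)=0$. Thus
\[
P_NF=Q_{>\Lambda}P_NF+Q_{\le\Lambda}P_N
\big(u_1u_2u_3^h+u_1^hu_2u_3^l+u_1^lu_2^hu_3^l\big).
\]
By Lemma~\ref{disp} we may discard the outer $Q_{\le\Lambda}$, use the smoothing
bound for $u_1^l$, and use the maximal bounds for $u_3^l$. By \eqref{two},
\eqref{mod} and Bernstein's inequality,
\begin{align*}
N_1^2N^{-1}\|Q_{>\Lambda}P_NF\|_{L^2_{x,t}}
&\les(N_1/N)(N_2N_3)^{\frac14},\\
N_1^2\|u_1u_2u_3^h\|_{L^1_tL^2_x}
&\le N_1^2\|u_1\|_{L^\infty_xL^2_t}\|u_2\|_{L^2_xL^\infty_t}
\|u_3^h\|_{L^2_tL^\infty_x}
\les N_2^{\frac34}(N_3/\mu)^{\frac12},\\
N_1^2N^{-1}\|u_1^hu_2u_3^l\|_{L^1_xL^2_t}
&\le N_1^2N^{-1}\|u_1^h\|_{L^2_{x,t}}\|u_2\|_{L^4_xL^\infty_t}
\|u_3^l\|_{L^4_xL^\infty_t}\\
&\les(N_1/N)(N_2N_3)^{\frac14},\\
N_1^2\|P_N(u_1^lu_2^hu_3^l)\|_{L^1_tL^2_x}
&\les N_1^2\mu^{\frac12}\|u_2^h\|_{L^2_{x,t}}
\|u_1^l\|_{L^\infty_xL^2_t}\|u_3^l\|_{L^2_xL^\infty_t}\les N_3^{\frac34}.
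\end{align*}
In the last line Bernstein's inequality is applied to $u_2^h$ if $\mu=N_2$ and
to $P_N$ if $\mu=N$. Since $N_1/N\sim N_2/\mu$ and $1\le\mu\le N_2$, each of the
four bounds is $O(N_2^{-1/4}A)$.
\end{proof}

\begin{thm}\label{thm-tri}
For $s\ge3/4$ and nonnegative integers with $j_1+j_2+j_3\le2$,
\[
\|\pa_x^{j_1}u_1\,\pa_x^{j_2}u_2\,\pa_x^{j_3}u_3\|_{Y^s}
\les\sum_{i}\|u_i\|_{S^s}\prod_{l\ne i}\|u_l\|_{S^{3/4}} .
\]
\end{thm}

\begin{proof}
Decompose the factors and relabel them so that $N_1\ge N_2\ge N_3$. The
derivatives cost at most $N_1^2$. Put $c_{1,M}=M^s\|P_Mu_1\|_{S_M}$ and
$c_{i,M}=M^{3/4}\|P_Mu_i\|_{S_M}$ for $i=2,3$. As $(N/N_1)^{s-3/4}\les1$, we
must bound $\sum\Gamma c_{1,N_1}c_{2,N_2}c_{3,N_3}$ in $\ell^2_N$.

In case (a), $N_1\sim N$, and we use Cauchy--Schwarz in $N_2\sim N_3$. In case
(b) we use Cauchy--Schwarz in $N_1\sim N_2$ and Schur's test in $N\les N_3$. In
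case (c), $\Gamma\les(N/N_1)^{1/8}(N_2N_3)^{-1/16}$, and we use Schur's test in
$N\les N_1$.
\end{proof}

The dyadic series thus converges in $Y^s$. Its sum defines $\cN_3$ on $S^{3/4}$,
and this definition is local in time.

\subsection{Quintilinear estimate}

\begin{thm}\label{thm-quin}
For $s\ge3/4$ and $j\in\{0,1\}$,
\[
\|u_1u_2u_3u_4\,\pa_x^ju_5\|_{Y^s}
\les\sum_{i}\|u_i\|_{S^s}\prod_{l\ne i}\|u_l\|_{S^{3/4}} .
\]
\end{thm}

\begin{proof}
Take dyadic pieces of unit norm, relabelled so that $N_1\ge\dots\ge N_5$. Place
the first in $L^\infty_xL^2_t$, the next two in $L^4_xL^\infty_t$, and the last
two in $L^\infty_{x,t}$. This gives
\[
N_1\|u_1\cdots u_5\|_{L^1_tL^2_x}\les N_1\|u_1\cdots u_5\|_{L^2_{x,t}}
\les(N_2N_3)^{\frac14}(N_4N_5)^{\frac12}.
\]
The sums in $N_2,\dots,N_5$ converge, and Schur's test handles $N\les N_1$.
\end{proof}

\subsection{A linear equation with a large coefficient}
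Let $b(x)$ take values in the real-linear maps of $\C$, with Fourier support in
$[-4,4]$. Define
\[
\cK v=\cD\big(\one_{[0,1]}(t)\,b\,v_{xx}\big).
\]

\begin{prop}\label{volterra}
For $s\ge0$ and $B\ge1$ there are $\delta,C>0$ such that, if $\|b\|_1\le B$ and
$\|b\|_\infty\le\delta$, then $\|\cK^j\|_{S^s\to S^s}\le C2^{-j}$ for all
$j\ge0$. In particular $I-\cK$ is invertible.
\end{prop}

\begin{proof}
For a large $\theta$, depending only on $s$, let
\[
\omega(x)=\exp\Big(\theta\int_{-\infty}^x|b|\Big),\qquad
z_N(v)=N\|\omega^{-1}v_N\|_{L^\infty_xL^2_t},\qquad
\|v\|_Z^2=\sum_NN^{2s}z_N(v)^2 .
\]
Then $1\le\omega\le e^{\theta B}$ and $\|v\|_Z\le\|v\|_{S^s}$. Choose $\delta$
so small that $\|b\omega\|_\infty+\|b\omega\|_2\le\theta^{-1}$. Then
$|\omega'|\le1$, so $\omega(y')\le(1+|y-y'|)\omega(y)$. Since $\pa_x^2v_M$ is
the convolution of $M^2v_M$ with an $L^1$-normalized Schwartz kernel of width
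$M^{-1}\le1$,
\[
\|\pa_x^2v_M(y,\cdot)\|_{L^2_t}\les M\omega(y)z_M(v).
\]
Here and below the implicit constants do not depend on $\theta$ or $B$.

By the Fourier support of $b$, we have $P_N\cK v=P_N\cD F^N$ with
$F^N=\one_{[0,1]}b\sum_{M\sim N}\pa_x^2v_M$, and
\[
\|F^N(y,\cdot)\|_{L^2_t}\les N|b(y)|\omega(y)\zeta_N,\qquad
\zeta_N=\sum_{M\sim N}z_M(v).
\]
Hence \eqref{lin1} gives $\|\cK v\|_{S^s}\les Be^{\theta B}\|v\|_Z$. Next,
$|b|\omega=\omega'/\theta$, so
\[
\int\big(\one_{y<x}+\langle x-y\rangle^{-2}\big)|b(y)|\omega(y)\,dy
\les\theta^{-1}\omega(x).
\]
By \eqref{oneside}, $z_N(\cK v)\les\theta^{-1}\zeta_N$ for $N\ge2$. The same
holds for $N=1$ by \eqref{lin1}, since
$\|F^1\|_{L^1_tL^2_x}\les\|b\omega\|_2\zeta_1$. For large $\theta$ we obtain
$\|\cK v\|_Z\le\frac12\|v\|_Z$. Therefore
$\|\cK^jv\|_{S^s}\les Be^{\theta B}2^{-j}\|v\|_{S^s}$.
\end{proof}

\subsection{Local well-posedness}

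\begin{proof}[Proof of Theorem \ref{thm-lwp}]
For dyadic $\ell\le1$, the scaling $u\mapsto\ell^{1/2}u(\ell x,\ell^3t)$ is an
isomorphism of $S^s$, because each term of the $S_N$ norm is homogeneous. The
reflection $(x,t)\mapsto(-x,-t)$ preserves $S^s$ and only changes the sign of
$\cN_3$. Forward and backward solutions can be joined by \eqref{cut}. So it
suffices to solve on $[0,1]$ when
\[
\|u_0\|_2\le R,\qquad\|u_0\|_{\dot H^{3/4}}\le\epsilon=\epsilon(s,R,\cN).
\]
Scaling multiplies the last norm by $\ell^{3/4}$, which gives the stated $T$.
Constants below may depend on $s,R,\cN$, but not on $\epsilon$.

\emph{Existence.} Let $\phi=P_1u_0$. Then
\[
\|u_0-\phi\|_{H^{3/4}}+\|\phi'\|_2+\|\phi\|_\infty^2+\|\phi^2\|_2^2\les\epsilon .
\]
Let $b(x)$ be the coefficient of $v_{xx}$ in the linearization of $\cN_3$ at
$\phi$. It is quadratic in $\phi$, so $\|b\|_1\les1$ and
$\|b\|_\infty\les\epsilon$. For small $\epsilon$, Proposition~\ref{volterra}
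applies on $S^{3/4}$ and on $S^s$. With $\chi=\chi(t)$, put
\[
u=\chi\phi+v,\qquad \cR(v)=\cN(\chi\phi+v)-\chi^2bv_{xx}+\chi\phi''' .
\]
Then $u$ solves \eqref{eq0} on $[0,1]$ provided that
\begin{equation}\label{fix}
v=(I-\cK)^{-1}\big(\chi W(t)(u_0-\phi)+\cD\cR(v)\big).
\end{equation}

Choose $\eta\in(0,1]$ with $\eta\|u_0\|_{H^s}\le\epsilon$. We use the norms
\[
\|\cdot\|_S=\|\cdot\|_{S^{3/4}}+\eta\|\cdot\|_{S^s},\qquad
\|\cdot\|_Y=\|\cdot\|_{Y^{3/4}}+\eta\|\cdot\|_{Y^s}
\]
on functions supported in $|t|\le2$. By Theorems~\ref{thm-tri} and
\ref{thm-quin}, the cubic and quintic products are bounded from $S$ to $Y$,
uniformly in $\eta$. Also $\|\chi g\|_S+\|\chi^2g\|_S\les\|g\|_2$ when $g=g(x)$
has Fourier support in $[-4,4]$.

Every term of $\cR(0)$ contains a derivative of $\phi$. So does every term of
$\cR(v)$ that is linear in $v$, except those of the form $\chi^4\phi^4v_x$, up
to conjugates. We regard these as trilinear in $\chi^2\phi^2$, $\chi^2\phi^2$
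and $v$. For $\|v\|_S,\|w\|_S\le1$ we thus get
\begin{equation}\label{contr}
\|\cR(0)\|_Y\les\epsilon,\qquad
\|\cR(v)-\cR(w)\|_Y\les(\epsilon+\|v\|_S+\|w\|_S)\|v-w\|_S .
\end{equation}
So the right side of \eqref{fix} is a contraction on a ball
$\|v\|_S\le C\epsilon$ when $\epsilon$ is small.

\emph{Uniqueness.} Let $u$ be any solution in $S^{3/4}$ near $t=0$, rescaled as
above. Extend it with support in $|t|\le2$, and let $F=\cN(u)\in Y^{3/4}$. Put
\[
F'=\one_{[0,T']}P_{\le K}F+P_{>K}F .
\]
Taking $K$ large and then $T'$ small gives $\|F'\|_{Y^{3/4}}\le\epsilon$. Here
we use dominated convergence, and we measure truncated terms of the third type
in $L^1_tL^2_x$. On $[0,T']$ the function $u-\phi$ equals
$\chi(W(t)u_0-\phi)+\cD F'$, whose $S^{3/4}$ norm is $O(\epsilon)$.

The values of $\cK v$ and $\cD\cR(v)$ on $[0,T']$ depend only on the values of
$v$ there. Hence Proposition~\ref{volterra}, \eqref{fix} and \eqref{contr} pass
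to $S^{3/4}([0,T'])$, and any two solutions agree on some $[0,T']$. A continuity
argument gives uniqueness on the whole interval.

\emph{Dependence on the data.} With $\phi$ fixed, the contraction works for all
data within distance $\epsilon$ of $u_0$ in $H^s$, and the fixed point is
Lipschitz in the datum. The parameters $\ell,\eta$ and all constants can be
chosen uniformly on a ball of $H^s$. Since balls are convex, the solution map is
Lipschitz on the whole ball.
\end{proof}

\section{A priori estimates in Sobolev spaces}\label{sec4}

\subsection{Jost solutions}
Let $\|u\|_2\le R$ with $R\ge1$. For $\Im\lambda^2>0$ put
\[
k=\lambda^2,\qquad\rho=\frac{|k|}{\Im k},\qquad
\cG f(x)=\int_{-\infty}^xe^{2ik(x-y)}f(y)\,dy .
\]
Then $\|\cG f\|_2\le\|f\|_2/(2\Im k)$ and
$\|\cG f\|_\infty\le\|f\|_2/(2\sqrt{\Im k})$, and $\cG f$ vanishes at
$\pm\infty$ for $f\in L^2$. Since $U$ has trace zero, Wronskians of solutions of
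\eqref{spec} are constant. In particular, two solutions that vanish at the same
end of $\R$ are proportional.

\begin{lem}\label{jost}
Equation \eqref{spec} has unique solutions $\psi^\pm=e^{\pm ikx}m^\pm$ with
$m^-(-\infty)=(1,0)^T$ and $m^+(+\infty)=(0,1)^T$. The maps $u\mapsto m^\pm$ are
smooth from $L^2$ to $L^\infty$. With $\Psi=(\psi^-,\psi^+)$, the function
$a(\lambda;u)=\det\Psi=m^-_1(+\infty)$ is holomorphic in $k$, and
\begin{equation}\label{upper}
\|m^\pm\|_\infty+|a|\le e^{C_R\rho}.
\end{equation}
\end{lem}

\begin{proof}
The equations for $m^-$ are
\[
m_1^-=1+\lambda\int_{-\infty}^xum_2^-,\qquad m_2^-=-\lambda\cG(\bar um_1^-).
\]
Eliminating $m^-_2$ gives a Volterra equation for $m_1^-$. Since
\[
|k|\iint_{z<y}|u(y)|e^{-2(y-z)\Im k}|u(z)|\,dz\,dy\le\tfrac12\rho R^2,
\]
the $j$th term of its Neumann series is at most $(\rho R^2/2)^j/j!$. This gives
the bounds, smoothness and holomorphy. Replacing $u(x)$ by $\bar u(-x)$
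exchanges $(m_1^-,m_2^-)(x)$ with $(m_2^+,m_1^+)(-x)$, which handles $m^+$.
Evaluating the Wronskian at $+\infty$ gives $a=m_1^-(+\infty)$.
\end{proof}

Set $\varepsilon=\varepsilon(\lambda;u)=\|\lambda\cG\bar u\|_\infty$.

\begin{lem}\label{ric}
{\rm(a)} If $\varepsilon\le(4R\sqrt\rho)^{-1}$, then $m_1^-$ has no zeros, and
$p=m_2^-/m_1^-$ satisfies
\[
p=-\lambda\cG(\bar u+up^2),\quad\|p\|_\infty\le2\varepsilon,\quad
\|p\|_2\le\frac{|\lambda|R}{\Im k},\quad a=\exp\Big(\lambda\int up\Big).
\]
{\rm(b)} For each $\rho_0\ge1$ there is a set $\mathcal B(u,\rho_0)\subset\Z$
with at most $J(R,\rho_0)$ elements such that $|a|\ge e^{-\rho_0R^2}$ whenever
$\rho\le\rho_0$ and $\lfloor\log_2|k|\rfloor\notin\mathcal B(u,\rho_0)$.
\end{lem}

\begin{proof}
(a) We may assume $u\ne0$. Near $-\infty$ the function $p$ is defined, tends to
zero, and solves $p'=2ikp-\lambda\bar u-\lambda up^2$. This gives the integral
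equation. On any half-line $(-\infty,x]$ where $|p|\le2\varepsilon$, it yields
\[
|p|\le\varepsilon+2R\sqrt\rho\,\varepsilon^2\le\tfrac32\varepsilon .
\]
As $m_1^-$ and $m_2^-$ have no common zero, the bound extends to $\R$ by
continuity. The $L^2$ bound follows since $|p|\le\frac12$. The formula for $a$
follows from $(m_1^-)'=\lambda up\,m_1^-$.

(b) We have $|\xi-2k|\gtrsim(|\xi|+|k|)/\rho$. So for $2^j\le|k|<2^{j+1}$,
\[
\varepsilon\les\rho\,\varepsilon_j,\qquad
\varepsilon_j=\sum_{l\in\Z}2^{-|j-l|/2}\|\hat u\|_{L^2(2^l\le|\xi|<2^{l+1})} .
\]
Since $\sum\varepsilon_j^2\les R^2$, the hypothesis of (a) holds for
$\rho\le\rho_0$ outside a bounded number of values of $j$. It then gives
$|\lambda\int up|\le\rho R^2$.
\end{proof}

\begin{lem}\label{transport}
Fix $\lambda$ with $\Im\lambda^2>0$ and let $u\in C^1(I;H^\infty)$. Suppose
$U_t-V_x+[U,V]=0$, where $V$ is smooth, trace-free, bounded on compact time
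intervals, and tends to a constant matrix $c\sigma_3$ as $x\to\pm\infty$. Let
$\cT_t=V\cT$ and $\cT(x,0)=I$. Then
\begin{equation}\label{TPsi}
\cT(x,t)\Psi(x;u(0))=\Psi(x;u(t))e^{ct\sigma_3},\qquad
a(\lambda;u(t))=a(\lambda;u(0)).
\end{equation}
\end{lem}

\begin{proof}
The matrix $Z=\cT_x-U(t)\cT+\cT U(0)$ solves $Z_t=VZ$ and vanishes at $t=0$, so
$Z=0$. Thus $\cT\Psi(\cdot;u(0))$ solves \eqref{spec} with potential $u(t)$. As
$x\to\pm\infty$ we have $\cT\to e^{ct\sigma_3}$, which identifies its two
columns. Taking determinants gives the second identity.
\end{proof}

Where $a\ne0$, define functions $\alpha,\beta,\gamma$ by
\begin{equation}\label{green}
\begin{pmatrix}\alpha&\beta\\\gamma&-\alpha\end{pmatrix}=\Psi\sigma_3\Psi^{-1}
=\sigma_3+\frac2a\begin{pmatrix}m_1^+m_2^-&-m_1^+m_1^-\\
m_2^+m_2^-&-m_1^+m_2^-\end{pmatrix}.
\end{equation}
They solve \eqref{abc} and $\alpha_x=\lambda(u\gamma+\bar u\beta)$, and they
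tend to $1,0,0$ as $x\to\pm\infty$.

Now take $\lambda=\lambda_\kappa:=e^{i\pi/4}\sqrt\kappa$, so that $\rho=1$ and
$\cG=(2\kappa+\pa_x)^{-1}$. When Lemma~\ref{ric}(a) applies, $g=i\lambda p$
satisfies
\begin{equation}\label{geq}
g=\kappa\cG(\bar u+i\kappa^{-1}ug^2),\qquad
2g=\bar u+\kappa^{-1}(iug^2-g_x),\qquad\log a=-i\int ug .
\end{equation}

\begin{lem}\label{expand}
As $\kappa\to\infty$, uniformly for $u$ in bounded subsets of $H^\infty$, we
have $g\sim\sum_{j\ge0}g_j\kappa^{-j}$ in every $H^r$, where
\[
g_0=\tfrac12\bar u,\qquad 2g_{j+1}=iu\sum_{l=0}^jg_lg_{j-l}-\pa_xg_j .
\]
In the same sense, $\alpha-1,\beta,\gamma$ are asymptotic to the formal series
of Section~1.
\end{lem}

\begin{proof}
The operator $\kappa\cG$ has norm at most $\frac12$ on $L^\infty$ and on $H^r$.
So $2\varepsilon\le\kappa^{-1/2}\|u\|_\infty$, Lemma~\ref{ric}(a) applies for
large $\kappa$, and $\|g\|_\infty\le\|u\|_\infty$. For $r\ge1$ and large
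$\kappa$, the first equation in \eqref{geq} is a contraction on fixed balls of
$L^\infty$ and of $H^r$. Thus $g=O(1)$ in every $H^r$. Substituting repeatedly
into the second equation gives the expansion.

By symmetry $i\lambda p^+$, where $p^+=m_1^+/m_2^+$, has an expansion of the
same kind. So do
$(\alpha,\beta,\gamma)=(1+pp^+,-2p^+,2p)/(1-pp^+)$, in the powers of $\lambda$
used in Section~1. These expansions solve \eqref{abc} formally with
$\alpha_0=1$, and the formal solution is unique.
\end{proof}

Consequently $\log a(\lambda_\kappa;u)\sim\sum_jE_j(u)(i\kappa)^{-j}$, with
$E_j=-i^{j+1}\int ug_j$ and $E_0=-\frac i2\|u\|_2^2$. The function $\log a-E_0$
is the continuous logarithm of $a/\lim_{\kappa\to\infty}a$ that vanishes at
infinity. So it is determined by $a$, and so is every $E_j$ with $j\ge1$.

\subsection{Bounds on isospectral sets}
For $\cQ\subset\Sch(\R)$ let
\[
\cQ_*=\{u\in\Sch(\R):a(\cdot\,;u)\equiv a(\cdot\,;\tilde u)
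\text{ for some }\tilde u\in\cQ\},\qquad
e_\kappa(u)^2=\int\frac{\xi^2|\hat u(\xi)|^2}{\xi^2+4\kappa^2}\,d\xi ,
\]
with the unitary Fourier transform. We quote two results.

\begin{lem}\label{quoted}
{\rm(a) \cite[Theorem 1.5]{HGKV}} If $\cQ\subset\Sch(\R)$ is bounded and
equicontinuous in $L^2$, then so is $\cQ_*$.

{\rm(b) \cite[Lemma 2.3]{BLP}} Let $s>1$ be a noninteger, $r=\lfloor s\rfloor$
and $u\in\Sch(\R)$. For $\kappa\ge\kappa_0(\|u\|_{H^{1/3}})$,
\[
\Big|\Im\Big(\log a(\lambda_\kappa;u)-\sum_{j=0}^{2r+1}\frac{E_j(u)}{(i\kappa)^j}\Big)
-\frac{(-1)^re_\kappa(\pa_x^ru)^2}{2^{2r+1}\kappa^{2r}}\Big|
\le C(s,\|u\|_{H^r})\frac{1+\|u\|_{H^s}}{\kappa^{s+r+1}} .
\]
\end{lem}

Bounds like the following are known along the flows $n=2,3$
\cite{KNV,BLP,CCW}. We need them on entire isospectral sets, so we include a
proof.

\begin{prop}\label{apriori}
Let $s>0$ and let $\cQ\subset\Sch(\R)$ be bounded in $H^s$. Then $\cQ_*$ is
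bounded in $H^s$. If $s$ is not an integer and $\cQ$ is equicontinuous in $H^s$,
then so is $\cQ_*$.
\end{prop}

\begin{proof}
By Lemma~\ref{quoted}(a), $\cQ_*$ is equicontinuous in $L^2$ and lies in a ball
$\|u\|_2\le R$. Let $u\in\cQ_*$ and $\tilde u\in\cQ$ have the same $a$.

(1) {\bf Case} $s=r\in\{1,2,\dots\}$. The quantity
\begin{equation}\label{energy}
\mathcal E_r(u)=(-1)^r2^{2r+1}\Re\int ug_{2r}=\|\pa_x^ru\|_2^2+\mathcal P_r(u)
\end{equation}
is determined by $a$. By the recursion, $\mathcal P_r$ is a sum of integrals of
monomials with $2l+2$ factors and $2r-l$ derivatives, where $l\ge1$. After
integration by parts, one factor carries at most $r$ derivatives and each of the
others at most $r-1$. In particular $\mathcal E_r$ is bounded on $\cQ$.

Let $X=\|u\|_{H^r}$. For the top factor and one other we use
$\|\pa_x^ju\|_2\les_RX^{j/r}$. For the remaining $2l$ factors we use
\[
\|\pa_x^ju\|_\infty\les K^{j+\frac12}R+\|P_{>K}u\|_2^{1-\vartheta}X^\vartheta,
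\qquad\vartheta=(j+\tfrac12)/r<1 .
\]
The exponents of $X$ add up to $2$. Taking $K$ large, we get
$|\mathcal P_r(u)|\le\frac12\|\pa_x^ru\|_2^2+C$ on $\cQ_*$. The claim follows
from $\mathcal E_r(u)=\mathcal E_r(\tilde u)$.

(2) {\bf Case} $s=r+\sigma$, with $r\ge0$ an integer and $0<\sigma<1$. We claim
that for $\kappa\ge\kappa_0(\cQ)\ge1$,
\begin{equation}\label{ek}
e_\kappa(\pa_x^ru)^2\le3e_\kappa(\pa_x^r\tilde u)^2
+C\kappa^{-1-\sigma}(1+\|u\|_{H^s}).
\end{equation}
For $r\ge1$ this follows from Case (1) and Lemma~\ref{quoted}(b).

Let $r=0$ and $e=e_\kappa(u)=\|\pa_x\cG\bar u\|_2\le R$. Applying
$\|f\|_\infty^2\le\|f\|_2\|f'\|_2$ to the low and high frequencies of
$\cG\bar u$ gives
\begin{equation}\label{eps}
\varepsilon^2\les R^2K\kappa^{-1}+\|P_{>K}u\|_2\,e .
\end{equation}
So Lemma~\ref{ric}(a) applies on $\cQ_*$ for all $\kappa\ge\kappa_0$. Put
$\varphi=2\Im(\log a-E_0)$ and $h=\bar u-2g=\kappa^{-1}(g_x-iug^2)$. Using
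$u=\bar h+2\bar g$ twice, we find
\[
\varphi=\Re\int uh=\|h\|_2^2+2\Re\int\bar gh
=\|h\|_2^2-\frac2\kappa\Re\int i\bar hg|g|^2 .
\]
Now $|g|^2/\kappa=|p|^2\le4\varepsilon^2$ and $\|g\|_2\le R$. Also
$h=\pa_x\cG\bar u-2\kappa\cG(up^2)$, so
$|\|h\|_2-e|\le4R\varepsilon^2$. Hence
$|\varphi-e^2|\les_R\varepsilon^2e+\varepsilon^4$. By \eqref{eps} with $K$
large, $|\varphi-e^2|\le\frac12e^2+C\kappa^{-2}$ on $\cQ_*$. Since $\varphi$ is
determined by $a$, \eqref{ek} follows.

Integrating \eqref{ek} against $\kappa^{2\sigma-1}d\kappa$ over $[K,\infty)$,
with $K\ge\kappa_0$, we obtain
\[
\int_{|\xi|\ge K}|\xi|^{2s}|\hat u|^2\,d\xi\les
\int\frac{\xi^{2r+2}|\hat{\tilde u}|^2}{(\xi^2+K^2)^{1-\sigma}}\,d\xi
+K^{\sigma-1}(1+\|u\|_{H^s}).
\]
Taking $K=\kappa_0$ gives boundedness. Letting $K\to\infty$ gives
equicontinuity.
\end{proof}

\subsection{Global smooth solutions}

\begin{prop}\label{smooth}
For $u_0\in\Sch(\R)$, equation \eqref{KNn} has a global smooth solution with
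$u(0)=u_0$. Each $u(t)$ is a weak $L^2$ limit of elements of $\{u_0\}_*$.
\end{prop}

\begin{proof}
By Proposition~\ref{apriori}, $\{u_0\}_*$ is bounded in $H^\infty$. Let $\kappa$
be large and $\mu_l=\lambda_{l\kappa}$ for $1\le l\le n$, so that
$a(\mu_l;u_0)\ne0$. The Vandermonde system
\[
\sum_{l=1}^nc_l\mu_l^{-2j-2}=\tfrac\nu2\,\delta_{j,n-1},\qquad0\le j\le n-1,
\]
has a solution $c_l=O(\kappa^n)$. Using \eqref{green}, define
\[
F_\kappa(u)=\pa_x\sum_{l=1}^n
\Big(c_l\mu_l^{-1}\beta(\mu_l)-\overline{c_l\mu_l^{-1}\gamma(\mu_l)}\Big).
\]
Since $\bar\nu=-\nu$ and $\bar\gamma_j=\beta_j$, Lemma~\ref{expand} gives
\begin{equation}\label{approx}
F_\kappa(u)=\nu\,\pa_x\beta_{n-1}+O(\kappa^{-1})
\quad\text{in every $H^r$, uniformly on }\{u_0\}_* .
\end{equation}

We show that the solution of $u_t=F_\kappa(u)$, $u(0)=u_0$, is global and stays
in $\{u_0\}_*$. By \eqref{abc}, \eqref{green} and Lemma~\ref{jost}, $F_\kappa$
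is a smooth vector field on the open subset of $L^2$ where all $a(\mu_l;u)\ne0$.
Moreover
\begin{equation}\label{ptw}
|F_\kappa(u)|\le C\big(|u|+e^{-|\cdot|}*|u|\big),
\end{equation}
with $C$ depending only on $\kappa$, $\|u\|_2$ and $\min_l|a(\mu_l;u)|$. Its
local flow is smooth and commutes with translations. A function lies in
$H^\infty$ exactly when its translates form a smooth curve in $L^2$. So the
solution is smooth in time with values in $H^\infty$. By \eqref{ptw} and
Gronwall's inequality with the weights $\min(\langle x\rangle,K)^r$,
$K\to\infty$, it also satisfies $\langle x\rangle^ru(t)\in L^2$ for all $r$.
Hence $u(t)\in\Sch(\R)$.

For $\lambda^2\ne\mu^2$ let
\[
V_\mu(\lambda)=\frac1{\mu^2-\lambda^2}
\begin{pmatrix}\lambda^2\alpha(\mu)&\lambda\mu\beta(\mu)\\
\lambda\mu\gamma(\mu)&-\lambda^2\alpha(\mu)\end{pmatrix}.
\]
The differential equations for $\alpha,\beta,\gamma$ give
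\[
\pa_xV_\mu-[U(\lambda),V_\mu]
=\frac\lambda\mu\begin{pmatrix}0&\beta_x(\mu)\\\gamma_x(\mu)&0\end{pmatrix}.
\]
Put $\tilde V=\sum_lc_lV_{\mu_l}$. Since $U(\bar\lambda)^*=-U(\lambda)$, the
matrix $\tilde V(\lambda)-\tilde V(\bar\lambda)^*$ satisfies the hypotheses of
Lemma~\ref{transport} along our solution, for $\lambda^2\ne\mu_l^2$. So $a$ is
conserved for these $\lambda$, and by continuity for all $\lambda$. Thus
$u(t)\in\{u_0\}_*$. In particular $\|u(t)\|_2$ is bounded and the numbers
$a(\mu_l;u(t))$ are constant, so \eqref{ptw} shows that the solution is global.

Call this solution $u^\kappa$. By \eqref{approx} and the Arzel\`a--Ascoli
theorem, a sequence $u^{\kappa_j}$ with $\kappa_j\to\infty$ converges locally
uniformly on $\R^2$, together with all $x$-derivatives. The limit lies in
$L^\infty(\R;H^r)$ for all $r$ and solves the integral form of \eqref{KNn}. It
is therefore Lipschitz in time with values in every $H^r$.
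\end{proof}

\section{Global well-posedness}\label{sec5}

For a smooth solution $u$ of \eqref{KNn}, let $\cT(x,t,\lambda)$ solve
\[
\cT_t=V\cT,\qquad\cT(x,0,\lambda)=I,
\]
with $V$ as in \eqref{V}. It is entire in $\lambda$. The matrix $V$ is
trace-free, vanishes at $\lambda=0$, and satisfies
$V(\bar\lambda)^*=-V(\lambda)$. Therefore
\begin{equation}\label{sym}
\det\cT=1,\qquad\cT|_{\lambda=0}=I,\qquad
\cT(\bar\lambda)^*=\cT(\lambda)^{-1}.
\end{equation}
We use the operator norm, for which $\|X^{-1}\|=\|X\|/|\det X|$ on $2\times2$
matrices. Thus $\|\cT(\bar\lambda)\|=\|\cT(\lambda)\|\ge1$.

The solution can be recovered from $\cT$. Indeed
$\pa_\lambda\cT_{12}(x,t,0)=\nu\int_0^t\beta_{n-1}\,dt'$, so \eqref{KNn} gives
\begin{equation}\label{recover}
\int_x^y\big(u(z,t)-u(z,0)\big)\,dz
=\pa_\lambda\cT_{12}(y,t,0)-\pa_\lambda\cT_{12}(x,t,0).
\end{equation}

\begin{prop}\label{growth}
If $\|u(0)\|_2\le R$, then for all $x$, $t$ and $\lambda\in\C$,
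\[
\log\|\cT(x,t,\lambda)\|\le C_{R,n}\big(1+|t||\lambda|^{2n}\big).
\]
\end{prop}

\begin{proof}
By translation take $x=0$. The function $v=\log\|\cT(0,t,\cdot)\|$ is
continuous, nonnegative and subharmonic on $\C$. Constants below depend only on
$R$ and $n$.

\emph{Step 1: a bound off the axes.} Identify the first or the third quadrant
with the upper half-plane through $k=\lambda^2$. Lemma~\ref{transport} applies
with $c=\nu k^n$. By \eqref{TPsi}, \eqref{upper} and conservation of the $L^2$
norm,
\begin{equation}\label{v1}
v\les\rho+|t||k|^n+\log^-|a|,\qquad\log^-=\max(-\log,0).
\end{equation}
Let $D(z,\tau)$ denote a hyperbolic disc in the half-plane, and $dA$ hyperbolic
area. Subharmonic functions satisfy the sub-mean value inequality on these discs
with respect to $dA$, as one sees in the disc model. The area of $D(z,\tau)$ is
$O(e^\tau)$, and $\rho(z)$ is the hyperbolic cosine of the distance from $z$ to
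the imaginary axis, which is attained at $i|z|$.

Fix $k$. By Lemma~\ref{ric}(b) with $\rho_0=1$, there is a point $k_0$ on the
imaginary axis with $|k_0|\sim|k|$ at which $|a|\ge e^{-R^2}$. Then
$D(k,1)\subset D:=D(k_0,\tau)$ for some $\tau$ with $e^\tau\les\rho(k)$. On $D$
we have $\log^+|a|\les e^\tau$ by \eqref{upper}. The sub-mean value inequality
for $\log|a|$ gives
\[
\int_{D(k,1)}\log^-|a|\,dA\le\int_D\log^+|a|\,dA+R^2\int_DdA\les\rho(k)^2 .
\]
On $D(k,1)$ both $\rho(z)$ and $|z|$ are comparable to their values at $k$.
Averaging \eqref{v1} over this disc, we obtain
\begin{equation}\label{v2}
v(\lambda)\les|\sin(2\arg\lambda)|^{-2}+|t||\lambda|^{2n}.
\end{equation}
Since $v(\bar\lambda)=v(\lambda)$, this holds in all four quadrants.

\emph{Step 2: crossing the axes.} We use the inequality
\begin{equation}\label{HL}
\sup_{|\lambda|\le L}v^{1/4}\les L^{-2}\int_{|\lambda|\le2L}v^{1/4},
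\end{equation}
with Lebesgue measure, which goes back to Hardy and Littlewood (see \cite{FS}).
To prove it, let $d(z)=2L-|z|$ and let $z$ maximize $d^8v$ on $|z|\le2L$. We may
assume that the maximum is positive. On the Euclidean disc with centre $z$ and
radius $d(z)/2$ we have $v\le2^8v(z)$. The sub-mean value inequality on that
disc gives
\[
v(z)\les d(z)^{-2}v(z)^{3/4}\int_{|\lambda|\le2L}v^{1/4}.
\]
So $\max(d^2v^{1/4})\les\int v^{1/4}$, which is \eqref{HL}.

The function $|\sin2\vartheta|^{-1/2}$ is integrable in $\vartheta$. Inserting
\eqref{v2} into \eqref{HL} therefore gives
$\sup_{|\lambda|\le L}v\les1+|t|L^{2n}$.
\end{proof}

\begin{prop}\label{rigid}
Let $u_j$ be smooth solutions of \eqref{KNn}, defined on intervals containing
$0$ and $t_j$. If $t_j\to t$ and $u_j(0)\wto f$ in $L^2$, then $u_j(t_j)$
converges weakly in $L^2$. The limit depends only on $f$ and $t$.
\end{prop}

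\begin{proof}
The last assertion follows from the first by interlacing two sequences. Let
$\|u_j(0)\|_2\le R$, so that also $\|u_j(t_j)\|_2\le R$. Step functions are
dense in $L^2$. By \eqref{recover} it thus suffices to show that, for each $x$,
the functions $\cT_j=\cT(x,t_j,\cdot\,;u_j)$ converge locally uniformly on $\C$.
By translation take $x=0$.

By Proposition~\ref{growth} the $\cT_j$ form a normal family. Let $\Theta$ and
$\tilde\Theta$ be the limits along two subsequences $(j_l)$ and $(\tilde j_l)$,
and put
\[
E=\Theta\,\tilde\Theta^{-1}.
\]
By \eqref{sym} and Proposition~\ref{growth}, $E$ is entire of order at most
$2n$, $E(0)=I$, and $\|E(\bar\lambda)\|=\|E(\lambda)\|$. We must show that
$E\equiv I$.

Fix a ray from the origin on which $\Im\lambda^2>0$. On it $\rho$ equals a
constant $\rho_0$. By Lemma~\ref{ric}(b), each set
\[
\mathcal B_l=\mathcal B(u_{j_l}(0),\rho_0)\cup\mathcal B(u_{\tilde j_l}(0),\rho_0)
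\]
has at most $2J(R,\rho_0)$ elements. So only finitely many integers belong to
$\mathcal B_l$ for all large $l$. Hence for every sufficiently large $\lambda$
on the ray there are infinitely many $l$ with
\[
|a(\lambda;u_{j_l}(0))|\ge e^{-\rho_0R^2},\qquad
|a(\lambda;u_{\tilde j_l}(0))|\ge e^{-\rho_0R^2}.
\]
Fix such a $\lambda$ and keep only these $l$. By \eqref{upper} we may pass to a
further subsequence along which
\[
\Psi(0;u_{j_l}(0))\to X_0,\qquad\Psi(0;u_{j_l}(t_{j_l}))\to X_1,
\]
and likewise $\tilde X_0,\tilde X_1$ for $(\tilde j_l)$. Since $a$ is conserved,
these four matrices and their inverses are bounded by a constant $C(R,\rho_0)$.
By \eqref{TPsi},
\[
\Theta(\lambda)=X_1e^{\nu k^nt\sigma_3}X_0^{-1},\qquad
\tilde\Theta(\lambda)=\tilde X_1e^{\nu k^nt\sigma_3}\tilde X_0^{-1}.
\]

We claim that $X_0^{-1}\tilde X_0$ is diagonal. By \eqref{spec} and
\eqref{upper}, the functions $\psi^\pm(\cdot\,;u_{j_l}(0))$ are bounded in
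$H^1_{\rm loc}$. A subsequence converges locally uniformly. Since
$u_{j_l}(0)\wto f$, the limits solve \eqref{spec} with potential $f$, and they
are $O(e^{\mp x\Im k})$. The same is true along $(\tilde j_l)$. So the first
columns of $X_0$ and $\tilde X_0$ are the values at $0$ of two solutions of the
same equation, both vanishing at $-\infty$. They are therefore proportional. The
second columns are proportional for the same reason at $+\infty$. This proves
the claim.

A diagonal matrix commutes with $e^{\nu k^nt\sigma_3}$, so the exponentials
cancel:
\[
E(\lambda)=X_1X_0^{-1}\tilde X_0\tilde X_1^{-1}.
\]
Hence $\|E(\lambda)\|\le C(R,\rho_0)^4$ for all large $\lambda$ on the ray. By
symmetry, $E$ is bounded on every ray not contained in a coordinate axis.
Finitely many such rays divide $\C$ into sectors of opening less than
$\pi/(2n)$. By the Phragm\'en--Lindel\"of principle $E$ is bounded in each
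sector. Liouville's theorem gives $E\equiv E(0)=I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-gwp}]
For $f\in L^2$ choose Schwartz functions converging to $f$ in $L^2$, and let
$u_j$ be global smooth solutions with these data, given by
Proposition~\ref{smooth}. Define $\Phi_tf$ as the weak limit of $u_j(t)$. By
Proposition~\ref{rigid} this is well defined, and $u(t)=\Phi_tu(0)$ for every
smooth solution. Clearly $\|\Phi_tf\|_2\le\|f\|_2$.

The smooth solutions $u_j(t'+\cdot)$ have data converging weakly to
$\Phi_{t'}f$. Proposition~\ref{rigid} thus gives
$\Phi_t\Phi_{t'}f=\Phi_{t+t'}f$. In particular
\[
\|f\|_2=\|\Phi_{-t}\Phi_tf\|_2\le\|\Phi_tf\|_2\le\|f\|_2 ,
\]
which proves (i).

For (ii), fix a metric for the weak topology on a large ball of $L^2$. By the
definition of $\Phi$, there are smooth solutions $u_j$ such that $u_j(0)$ is
within $1/j$ of $f_j$ and $u_j(t_j)$ is within $1/j$ of $\Phi_{t_j}f_j$ in this
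metric. Proposition~\ref{rigid} now gives (ii).

If $f_j\to f$ strongly and $t_j\to t$, then $\Phi_{t_j}f_j\wto\Phi_tf$ by (ii),
and the norms converge by (i). So $\Phi$ is continuous on $\R\times L^2$. It is
unique because $\Sch(\R)$ is dense.

It remains to prove (iii) for $s>0$. If $f$ lies in the $H^s$ closure of a
bounded set $\cQ\subset\Sch(\R)$, then by Proposition~\ref{smooth} every
$\Phi_tf$ lies in the weak $L^2$ closure of $\cQ_*$. Taking for $\cQ$ the
Schwartz functions in a ball of $H^s$, we get the uniform bound from
Proposition~\ref{apriori}. Now let $f_j\to f$ in $H^s$ and $t_j\to t$.

Suppose that $s$ is not an integer. Choose $f_{j,l}\in\Sch(\R)$ with
$\|f_{j,l}-f_j\|_{H^s}\le2^{-j-l}$. The set $\cQ=\{f_{j,l}\}$ is precompact in
$H^s$. By Proposition~\ref{apriori}, the weak closure of $\cQ_*$ is bounded and
equicontinuous in $H^s$. It contains $\Phi_{t_j}f_j$ and $\Phi_tf$, so their
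convergence in $L^2$ implies convergence in $H^s$.

Suppose that $s=r$ is an integer. By the description following \eqref{energy},
$\mathcal P_r$ is continuous along sequences that are bounded in $H^r$ and
converge in $L^2$. Indeed, the top factor converges weakly in $L^2$, and the
others converge in $L^2\cap L^\infty$. Smooth solutions conserve $\mathcal E_r$,
by Lemmas~\ref{transport} and \ref{expand}. Approximation and weak lower
semicontinuity give $\mathcal E_r(\Phi_tf)\le\mathcal E_r(f)$ for all
$f\in H^r$, and the group property turns this into equality. Hence
$\|\pa_x^r\Phi_{t_j}f_j\|_2\to\|\pa_x^r\Phi_tf\|_2$. Together with weak
convergence in $H^r$, this gives strong convergence, and (iii) is proved.

Finally, let $u_0\in H^\infty$ and approximate it in $H^\infty$ by Schwartz
functions. By (iii) the corresponding solutions converge in $C([-T,T];H^r)$ for
all $r$ and $T$. So $t\mapsto\Phi_tu_0$ is a global smooth solution.
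\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The recursion gives $4i\beta_2=u_{xx}+3i|u|^2u_x-\frac32|u|^4u$. So \eqref{KN3}
is \eqref{KNn} with $n=3$, and Theorem~\ref{thm-gwp} applies. By
Proposition~\ref{lin}, smooth solutions belong to $S^{3/4}$ on compact time
intervals. They therefore coincide with the solutions of Theorem~\ref{thm-lwp}.
Both solution maps are continuous on $H^s$ for $s\ge3/4$, so they agree there.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams} J. Adams, \emph{Well-posedness for the dNLS hierarchy},
arXiv:2502.02181.

\bibitem{BLP} H. Bahouri, T. M. Leslie and G. Perelman, \emph{$H^s$ bounds for
the derivative nonlinear Schr\"odinger equation}, Math. Res. Lett. 30 (2023);
arXiv:2107.12297.

\bibitem{BP} H. Bahouri and G. Perelman, \emph{Global well-posedness for the
derivative nonlinear Schr\"odinger equation}, Invent. Math. 229 (2022).

\bibitem{BIKT} I. Bejenaru, A. D. Ionescu, C. E. Kenig and D. Tataru,
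\emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the
critical Sobolev spaces}, Ann. of Math. 173 (2011).

\bibitem{BT} I. Bejenaru and D. Tataru, \emph{Large data local solutions for the
derivative NLS equation}, J. Eur. Math. Soc. 10 (2008).

\bibitem{Be} C. Bennewitz, \emph{A proof of the local Borg--Marchenko theorem},
Comm. Math. Phys. 218 (2001).

\bibitem{CCW} M. Chen, T. Chen and Z. Wang, \emph{Well-posedness for KdV-type
equations with second-order derivative nonlinearities}, arXiv:2609.28975.

\bibitem{Do} Y. Domar, \emph{On the existence of a largest subharmonic minorant
of a given function}, Ark. Mat. 3 (1957).

\bibitem{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several
variables}, Acta Math. 129 (1972).

\bibitem{HG} B. Harrop-Griffiths, \emph{Large data local well-posedness for a
class of KdV-type equations II}, Int. Math. Res. Not. (2015); arXiv:1306.5791.

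\bibitem{HGKNV} B. Harrop-Griffiths, R. Killip, M. Ntekoume and M. Vi\c san,
\emph{Global well-posedness for the derivative nonlinear Schr\"odinger equation
in $L^2(\R)$}, arXiv:2204.12548.

\bibitem{HGKV} B. Harrop-Griffiths, R. Killip and M. Vi\c san, \emph{Large-data
equicontinuity for the derivative NLS}, Int. Math. Res. Not. (2023);
arXiv:2106.13333.

\bibitem{IK} A. D. Ionescu and C. E. Kenig, \emph{Global well-posedness of the
Benjamin--Ono equation in low-regularity spaces}, J. Amer. Math. Soc. 20 (2007).

\bibitem{KN} D. J. Kaup and A. C. Newell, \emph{An exact solution for a
derivative nonlinear Schr\"odinger equation}, J. Math. Phys. 19 (1978).

\bibitem{KPV1} C. E. Kenig, G. Ponce and L. Vega, \emph{Oscillatory integrals
and regularity of dispersive equations}, Indiana Univ. Math. J. 40 (1991).

\bibitem{KPV2} C. E. Kenig, G. Ponce and L. Vega, \emph{Well-posedness of the
initial value problem for the Korteweg--de Vries equation}, J. Amer. Math. Soc.
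4 (1991).

\bibitem{KNV} R. Killip, M. Ntekoume and M. Vi\c san, \emph{On the
well-posedness problem for the derivative nonlinear Schr\"odinger equation},
Anal. PDE 16 (2023); arXiv:2101.12274.

\bibitem{KV} R. Killip and M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$},
Ann. of Math. 190 (2019).

\bibitem{KVZ} R. Killip, M. Vi\c san and X. Zhang, \emph{Low regularity
conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).

\bibitem{KKZ} X. Kong, S. Kotani and S. Zhang, \emph{Global flows for the KdV
hierarchy with initial conditions having no restriction on Schr\"odinger
spectra}, arXiv:2611.29422.

\bibitem{LY} M. Luki\'c and G. Young, \emph{Uniqueness of solutions of the
KdV-hierarchy via Dubrovin-type flows}, arXiv:1910.10237.

\bibitem{Sa} A. Sakhnovich, \emph{Evolution of Weyl functions and
initial-boundary value problems}, arXiv:1507.08796.

\end{thebibliography}

\end{document}
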